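\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}

\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{cord}{Corollary D}
\newtheorem{conj}{Conjecture}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\PH}{\mathcal{PH}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{On the periodic orbits of Lyapunov stable classes\\ with an expanded bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a Lyapunov stable aperiodic class of a $C^1$-generic diffeomorphism has a non-trivial dominated splitting $E\oplus F$, then $E$ is contracted and $F$ is not expanded. Hence a bi-Lyapunov stable aperiodic class has no non-trivial dominated splitting. This proves two conjectures of X.~Wang. The main step is a finiteness theorem: $C^1$-open and densely, in a region with an expanded dominated bundle, every Lyapunov stable set contains one of finitely many periodic orbits. It extends the finiteness of partially hyperbolic quasi-attractors from one-dimensional center to center of any dimension.
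\end{abstract}

\section{Introduction}

A basic problem in dynamics is to describe the attractors of a typical system. A hyperbolic diffeomorphism has finitely many attractors, and each of them contains a periodic orbit. Both properties can fail for the quasi-attractors of $C^1$-generic diffeomorphisms~\cite{bd}. We show that both hold as soon as one dominated bundle is uniformly expanded.

Let $M$ be a closed manifold of dimension $d\geq2$ and let $f\in\diff^1(M)$. An invariant splitting $E\oplus F$ over an invariant compact set is \emph{dominated}, and $F$ \emph{dominates} $E$, if $\|Df^m|_{E(x)}\|\,\|Df^{-m}|_{F(f^m(x))}\|\leq 1/2$ for some $m\geq 1$ and all $x$ in the set. A bundle $E$ is \emph{contracted} if $\|Df^m|_E\|\leq1/2$ for some $m\geq1$, and \emph{expanded} if it is contracted by $f^{-1}$.

Two points belong to the same \emph{chain recurrence class} if they lie on a common periodic $\vep$-pseudo-orbit for every $\vep>0$. A class without periodic points is \emph{aperiodic}. A non-empty invariant compact set $Q$ is \emph{Lyapunov stable} if each neighborhood of $Q$ contains all forward iterates of some neighborhood of $Q$. A \emph{quasi-attractor} is a class with a basis of neighborhoods $V$ such that $f(\overline V)\subset V$; it is Lyapunov stable. A property is \emph{generic} if it holds on a residual subset of $\diff^1(M)$.

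Generically, a class is either aperiodic or a homoclinic class~\cite{bc}. Lyapunov stable aperiodic classes do occur~\cite{bd}, but not far from homoclinic tangencies~\cite{y}; see also~\cite{cpu}. Wang~\cite{w} proved that a dominated splitting $E\oplus F$ on a generic Lyapunov stable aperiodic class has $E$ contracted \emph{or} $F$ expanded. His argument does not tell which case occurs, and he proposed the following two statements.

\begin{conj}[{\cite[Conjectures 2 and 3]{w}}]\label{conj}
Generically, the bundle $E$ above is always contracted. Generically, an aperiodic class which is Lyapunov stable for both $f$ and $f^{-1}$ has no non-trivial dominated splitting.
\end{conj}

Our first theorem proves both.

\begin{theoa}
For generic $f\in\diff^1(M)$, let $\Lambda$ be a Lyapunov stable aperiodic class. If $T_\Lambda M=E\oplus F$ is a non-trivial dominated splitting, then $E$ is contracted and $F$ is not expanded. If $\Lambda$ is also Lyapunov stable for $f^{-1}$, then it has no non-trivial dominated splitting.
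\end{theoa}

We deduce it from a robust statement about all Lyapunov stable sets. For a compact set $U\subset M$, write $\Lambda_g(U)=\bigcap_{n\in\mathbb Z}g^n(U)$. Let $\PH(U)$ be the open set of $g\in\diff^1(M)$ such that $\Lambda_g(U)$ has a dominated splitting $E\oplus F$ with $F$ non-trivial and expanded. Nothing is assumed about $E$.

\begin{theob}
For every compact set $U\subset M$ there is an open and dense subset $\mathcal O_U$ of $\PH(U)$ with the following property. Each $f\in\mathcal O_U$ has finitely many hyperbolic periodic orbits such that, for every $g$ close to $f$, every Lyapunov stable set of $g$ contained in $U$ contains the continuation of one of them.
\end{theob}

Distinct classes are disjoint, so the case $U=M$ gives:

\begin{corc}
Among the diffeomorphisms with a dominated splitting $TM=E\oplus F$, where $F\neq0$ is expanded, those in a $C^1$-open and dense subset have finitely many quasi-attractors, each containing a hyperbolic periodic orbit.
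\end{corc}

The closest earlier result is due to Crovisier, Potrie and Sambarino~\cite{cps}, who proved finiteness for splittings $E^s\oplus E^c\oplus E^u$ with $\dim E^c=1$ and $E^s,E^u$ non-trivial. The recent work~\cite{cpo} refines it in the same setting. The next corollary is the generic form of \cite[Theorem B]{cps}, which treats dimension three. It is a step towards the Bonatti--Palis conjecture stated there.

\begin{cord}
In any dimension, a generic diffeomorphism far from homoclinic tangencies either has finitely many quasi-attractors or has infinitely many sinks.
\end{cord}

Lyapunov stability is used in an essential way. We do not prove Crovisier's conjecture on the splitting of arbitrary aperiodic classes (see \cite{c4} and \cite[Conjecture 1]{w}).

The proof of Theorem B starts with a global perturbation which creates a dominated splitting into lines along a Cantor set of orbits in every Lyapunov stable set. We write $|\omega|$ for the length of a finite word $\omega$ in the letters $0,1$, and $|I|$ for the length of an arc $I$, in the metric fixed in Section~\ref{conventions}.

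\begin{prop}\label{tree}
Every neighborhood of $f\in\PH(U)$ contains a $C^\infty$ diffeomorphism $g_1$ with an invariant compact set $K$, an integer $T\geq1$ and a number $\ell>0$ such that:
\begin{enumerate}
\item $T_KM=E_1\oplus\dots\oplus E_d$, where each $E_i$ is one-dimensional and dominates $E_{i+1}$, and $E_1$ is expanded.
\item If $g$ is close to $g_1$, every Lyapunov stable set $Q\subset U$ of $g$ contains arcs $I_\omega$, lying in a strong unstable leaf, with $|g^{|\omega|T}(I_\omega)|=\ell$. The arcs $I_{\omega0},I_{\omega1}$ are disjoint subarcs of $I_\omega$, and the subarc between them is mapped by $g^{(|\omega|+1)T}$ to an arc of length at least $\ell$.
\item For each $\vartheta>0$ there are $n(\vartheta)$ and a neighborhood $\cU(\vartheta)$ of $g_1$, independent of $Q$, with the following property. If $g\in\cU(\vartheta)$ and $n(\vartheta)\leq n\leq|\omega|T-n(\vartheta)$, then $g^n(I_\omega)$ lies within $\vartheta$ of some $y\in K$, and its oriented unit tangent vectors lie within $\vartheta$ of one unit vector of $E_1(y)$.
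\end{enumerate}
\end{prop}

We then treat $E_2,\dots,E_d$ in turn. Orbits that contract the next bundle at a definite rate come close to one of finitely many stable discs. Along the other orbits, a perturbation at a much smaller scale makes this bundle expanded, provided that they avoid some thin walls. The branching of the arcs $I_\omega$ lets us avoid all the walls.

Several ideas come from earlier work. Placing perturbations so that every strong unstable leaf meets them is the strategy of~\cite{cps}. The linear algebra in Section~\ref{linear} is Millionshchikov's rotation method~\cite{m}, realized as in Franks' lemma~\cite{f}. The invariant family of arcs is modeled on blenders~\cite{bd96}, and the avoidance argument on Schmidt's games~\cite{s}.

\section{Preliminary}

\subsection{Dominated splittings and invariant manifolds}

We use the following standard facts; see \cite{bdv,hps}. A dominated splitting with given dimensions is unique. It extends, continuously and with uniform constants, to nearby invariant sets of nearby diffeomorphisms, and an expanded bundle remains expanded. If $F$ is expanded in a dominated splitting $E\oplus F$, each point has a \emph{strong unstable manifold} tangent to $F$. The local manifolds depend $C^1$-continuously on the point and on the diffeomorphism. For a $C^\infty$ diffeomorphism, discs whose backward iterates all remain tangent to the unstable cone field have uniformly bounded curvature.

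A Lyapunov stable set $Q$ contains every point whose backward orbit converges to $Q$. In particular, it contains the strong unstable manifolds of its points, for every expanded dominating bundle over every invariant compact subset of $Q$.

\subsection{Known results}

Let $\sigma_1\geq\dots\geq\sigma_d$ denote the singular values of a linear map.

\begin{theo}[{\cite[Theorem A]{bg}}]\label{BG}
An invariant compact set $K$ has a dominated splitting $E\oplus F$ with $\dim F=i$ if and only if $\sigma_{i+1}(Df^n(x))/\sigma_i(Df^n(x))$ tends to $0$ exponentially in $n$, uniformly in $x\in K$.
\end{theo}

\begin{theo}[{\cite[Proposition 1.4]{c3}}]\label{closing}
Let $\mu$ be a hyperbolic ergodic measure of $f\in\diff^1(M)$ whose splitting into stable and unstable spaces is dominated. Then there are hyperbolic periodic orbits with the same stable dimension which converge to $\supp\mu$ in the Hausdorff topology and whose invariant measures converge to $\mu$.
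\end{theo}

\begin{theo}[{\cite[Theorem A]{w}}]\label{wang}
For generic $f$, if a Lyapunov stable aperiodic class has a dominated splitting $E\oplus F$, then $E$ is contracted or $F$ is expanded.
\end{theo}

\begin{theo}[\cite{csy}; see {\cite[Theorem 3.1 and Remark 3.2]{cps}}]\label{CSY}
For generic $f$ far from homoclinic tangencies, every class either is a Hausdorff limit of sinks or has a dominated splitting $E\oplus F$ with $F\neq0$ expanded.
\end{theo}

\subsection{Conventions}\label{conventions}

Given $f\in\PH(U)$, we choose a smooth metric in which $F$ is expanded in one step, and we embed $M$ isometrically in some $\mathbb R^q$. Distances between points or vectors are Euclidean. Let $\pi$ be the nearest point projection from a fixed tubular neighborhood onto $M$, and let $\Pi_x$ be the orthogonal projection onto $T_xM$. Linear maps on different tangent spaces are compared after composing with $\Pi_x$. We write $\|g-h\|_0$ for the $C^0$ distance and $\|g\|_2$ for the $C^2$ norm of $g\circ\pi$.

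There are an open neighborhood $\cV$ of $f$, constants $\lambda>1$ and $\Delta\geq2\lambda$, a compact set $U''$, and a cone field $\mathcal C$ on an open set $U'\supset U''$ such that, for all $g\in\cV$:
\begin{itemize}
\item $\Lambda_g(U)\subset U''$, and the bundle $F$ of $g$ lies in $\mathcal C$;
\item if $x,g(x)\in U'$, then $Dg$ maps $\mathcal C(x)$ into $\mathcal C(g(x))$ and expands its vectors by at least $\lambda$;
\item $g$ and $g^{-1}$ are $\Delta/2$-Lipschitz.
\end{itemize}
All perturbations are taken in $\cV$. Thus each iterate multiplies the length of an arc in a strong unstable leaf of $Q$ by a factor in $[\lambda,\Delta]$.

\section{An expanded bundle forces periodic orbits: proof of Theorems A and B}

Let $f\in\PH(U)$, and take $g_1$ and $K$ from Proposition~\ref{tree}. If $K$ is empty, then diffeomorphisms close to $g_1$ have no Lyapunov stable set in $U$, so we assume that it is not. Fix a compact neighborhood $W$ of $K$ such that, for $g$ close to $g_1$, the splitting $E_1\oplus\dots\oplus E_d$ extends to $\Lambda_g(W)$ with uniform constants and with $E_1$ expanded. Put $F_i=E_1\oplus\dots\oplus E_i$ and $G_i=E_{i+1}\oplus\dots\oplus E_d$.

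\subsection{Existence of orbits avoiding thin walls}

For each small $s>0$, fix a maximal $s/2$-separated subset $\{c_1,c_2,\dots\}$ of $M$. Given $\beta\in(0,1/10)$, the \emph{walls at scale $s$} are the open set
\[
\Omega(s)=\bigcup_j\big\{x\in M:\ \big||x-c_j|-s\big|<2\beta s\big\}.
\]
A set of diameter at most $s$ meets at most $b$ of these shells, where $b$ depends only on $q$. The next proposition is proved in Section~\ref{avoid section}.

\begin{prop}\label{avoid}
There are a neighborhood $\cU$ of $g_1$ and positive constants $\alpha,\beta,\vep,\bar s$ with the following property. Let $\bar s>s_2>\dots>s_d>0$ and $s_{d+1}=\beta s_d$. Suppose that $g_2,\dots,g_d\in\cU$ are smooth, that $g\in\cU$, and that
\begin{equation}\label{scales}
\|g_i\|_2\leq\alpha/s_i\quad(2\leq i\leq d),\qquad \|g-g_i\|_0\leq\vep s_{i+1}\quad(1\leq i\leq d).
\end{equation}
Then every Lyapunov stable set $Q\subset U$ of $g$ contains a full orbit in $W\setminus\bigcup_{i=2}^d\Omega(s_i)$.
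\end{prop}

We fix these constants. Outside the walls, the derivative can be increased by a factor which does not depend on the scale.

\begin{lem}\label{gain}
There is $C>0$ such that, for every small $\eta>0$, every smooth $\chi:M\to[0,1]$ and all sufficiently small $s$, there is a smooth diffeomorphism $\phi_s$, equal to the identity where $\chi=0$, with
\[
\|\phi_s-\Id\|_0\leq C\eta s,\qquad\|D\phi_s-\Id\|\leq C\eta,\qquad\|\phi_s\|_2\leq C\eta/s .
\]
Moreover $D\phi_s=(1+\eta)\Id+O(s)$ on $\operatorname{int}\{\chi=1\}\setminus\Omega(s)$.
\end{lem}

\begin{proof}
Take a smooth function $\psi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1-\beta]$ and to $0$ on $[1+\beta,\infty)$. Put
\[
\psi_j(x)=\psi(|x-c_j|/s),\qquad Y(x)=\sum_j\psi_j(x)\prod_{i<j}(1-\psi_i(x))\,(x-c_j).
\]
Near each point only boundedly many $\psi_j$ are non-zero. Hence $Y$, $DY$, $D^2Y$ are bounded by constant multiples of $s$, $1$, $1/s$. Near a point outside $\Omega(s)$ we have $Y(x)=x-c_j$ for a single $j$. The map $\phi_s(x)=\pi(x+\eta\chi(x)Y(x))$ has the required properties, since the terms involving derivatives of $\chi$ are of lower order as $s\to0$.
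\end{proof}

\subsection{Existence of expanded bundles of increasing dimension}

We construct smooth diffeomorphisms $g_i$, decreasing open sets $\cU_i\ni g_i$ and compact sets $W_i$, for $1\leq i\leq d$, such that:
\begin{itemize}
\item[(a)] $F_i$ is expanded on $\Lambda_g(W_i)$ for every $g\in\cU_i$.
\end{itemize}
We start with $g_1$, $W_1=W$ and a small $\cU_1\subset\cU$.

\begin{lem}\label{step}
Suppose that (a) holds for some $i<d$. There are a smooth $g_{i+1}$, an open neighborhood $\cU_{i+1}\subset\cU_i$ of it, an arbitrarily small $s_{i+1}>0$, an open set $O_{i+1}$ and a finite set $\mathcal P_{i+1}$ of hyperbolic periodic orbits of $g_{i+1}$ such that (a) holds for $i+1$ with
\[
W_{i+1}=W_i\setminus\big(O_{i+1}\cup\Omega(s_{i+1})\big),
\]
and such that, for every $g\in\cU_{i+1}$:
\begin{itemize}
\item[(b)] if $y\in\Lambda_g(W_i)\cap\overline{O_{i+1}}$, the strong unstable manifold of $y$ tangent to $F_i$ meets the stable manifold of the continuation of an orbit of $\mathcal P_{i+1}$;
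\item[(c)] $\|g_{i+1}\|_2\leq\alpha/s_{i+1}$ and $\|g-g_i\|_0\leq\vep s_{i+1}$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda_{g_i}(W_i)$, and fix a thin cone field around $G_i$ near $\Lambda$. Shrink $\cU_i$ so that, for $g\in\cU_i$, the local strong unstable manifolds of $\Lambda_g(W_i)$ tangent to $F_i$ have uniform size and are uniformly transverse to this cone field. Then for each small $\delta>0$ there is $\delta'>0$ such that:
\begin{itemize}
\item[$(*)$] if $g\in\cU_i$ and $y\in\Lambda_g(W_i)$, the local manifold of $y$ meets transversally the interior of every $(d-i)$-disc of radius $\delta$, tangent to the cone field, whose center is within $\delta'$ of $y$.
\end{itemize}
By Lemma~\ref{gain} we can fix $\eta\in(0,1)$ so small that, for every $\chi$ and all sufficiently small $s$,
\begin{equation}\label{small}
g_i\circ\phi_s\in\cU_i,\qquad\|g_i\circ\phi_s\|_2\leq\alpha/s,\qquad\|g_i\circ\phi_s-g_i\|_0\leq\vep s/2 .
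\end{equation}

\emph{The stable discs.} For an invariant probability $\mu$ on $\Lambda$, put $e(\mu)=\int\log\|Dg_i|_{E_{i+1}}\|\,d\mu$. If $\mu$ is ergodic and $e(\mu)<0$, then $\mu$ is hyperbolic with stable bundle $G_i$. The periodic orbits given by Theorem~\ref{closing} have exponents along $E_{i+1}$ converging to $e(\mu)$. By Pliss' lemma and the domination, each of them eventually contains a point with a stable disc of radius $\delta$, where $\delta$ is independent of the orbit (see \cite[Section 8]{abc}). We thus find a hyperbolic periodic point $p_\mu$ with a closed disc $D_\mu\subset W^s(p_\mu)$ as in $(*)$, such that the open ball $O_\mu=B(p_\mu,\delta')$ meets $\supp\mu$. In particular $\mu(O_\mu)>0$.

The union of all the balls $O_\mu$ is the union of countably many of them. By ergodic decomposition, every invariant probability $\nu$ on $\Lambda$ with $e(\nu)\leq-\eta/4$ gives positive mass to some $O_\mu$. These measures form a compact set, so finitely many balls suffice. Let $O_{i+1}$ be their union, and let $\mathcal P_{i+1}$ consist of the orbits of their centers.

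Every invariant probability on $\Gamma=\Lambda_{g_i}(W_i\setminus O_{i+1})$ now has $e>-\eta/4$. Hence there is $n\geq1$ such that
\begin{equation}\label{lower}
\|Dg_i^n|_{E_{i+1}}\|\geq e^{-\eta n/3}\quad\text{on }\Gamma .
\end{equation}

\emph{The perturbation.} The forward iterates of the chosen discs $D_\mu$ form a compact set $S$. The forward orbit of each point of $S$ enters $O_{i+1}$, so $S\cap\Gamma=\emptyset$. Choose $\chi$ equal to $0$ near $S$ and to $1$ near $\Gamma$. Put $g_{i+1}=g_i\circ\phi_s$ and $s_{i+1}=s$.

Since $g_{i+1}=g_i$ near $S$, the chosen periodic orbits and stable discs are unchanged. By $(*)$, property (b) holds for $g_{i+1}$ with transverse intersections. By compactness it holds in a neighborhood of $g_{i+1}$. Property (c) follows from \eqref{small}.

As $s\to0$, the map $g_{i+1}$ converges uniformly to $g_i$. Thus $\Lambda_{g_{i+1}}(W_{i+1})$ lies in an arbitrarily small neighborhood of $\Gamma$. It avoids $\Omega(s)$, so on it
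\[
Dg_{i+1}=(1+\eta)Dg_i+o(1).
\]
The domination constants are uniform in $\cU_1$. Therefore any limit of the splittings of $g_{i+1}$ along these orbits is a dominated splitting for $g_i$ along an orbit of $\Gamma$, and by uniqueness it is the splitting of $g_i$. By \eqref{lower},
\[
\|Dg_{i+1}^n|_{E_{i+1}}\|\geq(1+\eta)^ne^{-\eta n/3}-o(1)>1
\]
on $\Lambda_{g_{i+1}}(W_{i+1})$ for small $s$. Hence $F_{i+1}$ is expanded there. This is an open property, which gives (a).
\end{proof}

\subsection{Every Lyapunov stable set contains a periodic orbit}

\begin{proof}[Proof of Theorem B]
Apply Lemma~\ref{step} for $i=1,\dots,d-1$, with $\bar s>s_2>\dots>s_d$. The whole tangent bundle is expanded over $\Lambda_{g_d}(W_d)$, so this set is a finite union of periodic sources. Shrink $\cU_d$ so that, for $g\in\cU_d$, the set $\Lambda_g(W_d)$ is contained in the continuations of these sources and $\|g-g_d\|_0\leq\vep\beta s_d$. Let $\mathcal P$ consist of these sources and of the continuations of the orbits in $\mathcal P_2,\dots,\mathcal P_d$.

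Let $g\in\cU_d$ and let $Q\subset U$ be Lyapunov stable for $g$. Condition \eqref{scales} holds, so $Q$ contains an orbit in $W$ that avoids all the walls. If this orbit avoids $O_2,\dots,O_d$, it lies in $\Lambda_g(W_d)$ and belongs to $\mathcal P$. Otherwise, let $i$ be the least index such that it has a point $y\in O_{i+1}$. Then $y\in\Lambda_g(W_i)$, and $Q$ contains the strong unstable manifold of $y$ tangent to $F_i$. By (b), $Q$ meets the stable manifold of an orbit of $\mathcal P$. Being closed and invariant, it contains that orbit.

The property in Theorem B is open by its formulation. We have shown that it holds for $g_d$, which can be taken arbitrarily close to $f$.
\end{proof}

\begin{proof}[Proof of Theorem A and Corollary D]
Let $U$ range over the finite unions of closures of elements of a countable basis of $M$. A generic $f$, and also its inverse, belongs to all the open and dense sets $\mathcal O_U\cup(\diff^1(M)\setminus\overline{\PH(U)})$. Hence every invariant compact set of $f$ with an expanded dominating bundle has a neighborhood $U$ such that $f\in\mathcal O_U$.

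Let $\Lambda$ be a Lyapunov stable aperiodic class with a non-trivial dominated splitting $E\oplus F$. If $F$ were expanded, Theorem B would give a periodic orbit in $\Lambda$. So $F$ is not expanded, and $E$ is contracted by Theorem~\ref{wang}. If $\Lambda$ is also Lyapunov stable for $f^{-1}$, the first argument applied to $f^{-1}$ shows that $E$ is not contracted, a contradiction.

For Corollary D, suppose that $f$ has finitely many sinks and a sequence of distinct quasi-attractors $Q_n$. A subsequence converges to a subset of a class $C$. This class is not isolated, so it is not a sink. By Theorem~\ref{CSY} it has an expanded dominating bundle, hence a neighborhood $U$ with $f\in\mathcal O_U$. But $U$ contains infinitely many of the disjoint sets $Q_n$, contradicting Theorem B.
\end{proof}

\section{Creating domination along a tree of arcs: proof of Proposition~\ref{tree}}

We shrink $\cV$ into the given neighborhood and replace $f$ by a $C^\infty$ element of $\cV$. We fix a small $\epsilon\in(0,1/2)$, so that the perturbation defined in Section~\ref{placing} stays in $\cV$.

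\subsection{Choice of the linear perturbations}\label{linear}

A \emph{frame} is an orthonormal basis. For a linear isomorphism $A$ and a frame $e$, let $A_*e$ be the Gram--Schmidt orthonormalization of $Ae$. In the frames $e$ and $A_*e$, the matrix of $A$ is upper triangular, with positive diagonal entries $a_1,\dots,a_d$. These entries are multiplicative under composition. Put $\gap(A,e)=\min_i a_i/a_{i+1}$.

\begin{lem}\label{rotation}
There is $c>0$ such that, for all $A$ and $e$, some rotation $B$ with $\|B-\Id\|\leq\epsilon$ satisfies $\gap(A,e')\geq c$ for every frame $e'$ within $c$ of $Be$.
\end{lem}

\begin{proof}
Let $P_i$ be a norm one operator on $\bigwedge^i\mathbb R^d$. The map $B\mapsto P_i(Be_1\wedge\dots\wedge Be_i)$ is analytic on $SO(d)$ and is not identically zero. So, given $P_1,\dots,P_d$ and $e$, some $B$ within $\epsilon$ of the identity makes all these vectors non-zero. By compactness of the set of data, $B$ can be chosen so that their norms exceed a uniform $2c'>0$. They then exceed $c'$ for all frames in a uniform neighborhood of $Be$.

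Take $P_i=\bigwedge^iA/\|\bigwedge^iA\|$. For such a frame we get $c'\leq a_1\cdots a_i/(\sigma_1\cdots\sigma_i)\leq1$ for all $i$. Hence $c'\sigma_i\leq a_i\leq\sigma_i/c'$, and the gap is at least $c'^2$.
\end{proof}

A \emph{control} is a $k$-tuple $w=(X_0,\dots,X_{k-1})$ of $q\times q$ matrices of norm at most $\epsilon$. For $x\in M$ and $T\geq k$, let $B_j=\Id+\Pi_{f^j(x)}X_j$ act on $T_{f^j(x)}M$, and put
\[
L(x,w)=Df^{T-k+1}\,B_{k-1}\,Df\,B_{k-2}\cdots Df\,B_0\ :\ T_xM\to T_{f^T(x)}M.
\]

\begin{lem}\label{controls}
There are $k$ and a finite set $\mathcal W$ of controls such that, for every $T\geq k$, every $x\in M$ and every frame $e$ at $x$, some $w\in\mathcal W$ satisfies $\gap(L(x,w),e)\geq4$.
\end{lem}

\begin{proof}
Choose $B_0$ by Lemma~\ref{rotation} for $Df^{k-1}(x)$ and $e$. For $1\leq j\leq k-2$, let $B_j$ be diagonal in the frame $(Df^j)_*B_0e$, with entries $(1+\epsilon)^{-i/d}$, $1\leq i\leq d$. These maps do not change the frames, and each multiplies every ratio $a_i/a_{i+1}$ by $(1+\epsilon)^{1/d}$. Choose $B_{k-1}$ by Lemma~\ref{rotation} for $Df^{T-k+1}(f^{k-1}(x))$ and the frame reached so far. The gap is at least $c^2(1+\epsilon)^{(k-2)/d}$. Fix $k$ so that this is at least $8$.

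The product $P=B_{k-1}Df\cdots Df\,B_0$ has a fixed number of bounded factors with bounded inverses. So a sufficiently small change of the $B_j$, uniformly in $x,e,T$, changes $\gap(P,e)$ by a factor less than $2$ and moves $P_*e$ by less than $c$. Any sufficiently fine finite net of controls can therefore serve as $\mathcal W$.
\end{proof}

\subsection{Choice of the perturbation neighborhoods}\label{placing}

Let $a>0$ be a small constant and let $r\to0$. Put
\[
T=\Big\lceil\frac{3a\log(1/r)}{\log\lambda}\Big\rceil,\qquad J=\Big\lfloor\frac{a\log(1/r)}{5d\log\Delta}\Big\rfloor,\qquad\theta=\frac{a\log\lambda}{20d\log\Delta},
\]
\[
H=\Delta^T,\qquad R=\Delta^Jr,\qquad\ell=\Delta^{-k}r/8,\qquad\ell_-=r^{1-a+\theta},\qquad\ell_+=r^{1-a-\theta}.
\]
We fix $a$ so small that $H^{10d}r\leq1$ for small $r$. Note that $\theta\leq a/40$ and, for small $r$,
\[
k\leq J\leq T/4,\qquad\lambda^T\geq r^{-3a},\qquad\lambda^J\geq r^{-3\theta},\qquad\ell_+^2=o(r).
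\]
In this section, implicit constants do not depend on $r$.

Let $Z$ be a maximal $\ell/4$-separated subset of $M$. The \emph{sites} of $z\in Z$ are the points $f^j(z)$, $0\leq j<k$. Distinct points $z,z'\in Z$ are \emph{neighbors} if $|f^i(z)-f^j(z')|\leq R$ for some $|i|,|j|\leq J$. The number of neighbors of a point is $O(J^2\Delta^{2dJ})$, which is at most $r^{-a/2}$. A \emph{segment} is a straight segment in $\mathbb R^q$ with endpoints in $Z$. There are $O(r^{-2d})$ segments.

\begin{lem}\label{marking}
There is $m$ such that, for all small $r$, one can mark some points of $Z$ and assign an element of $\mathcal W$ to each, so that:
\begin{enumerate}
\item for each segment of length at most $2\ell_-$, fewer than $m$ marked points have a site within $2r$ of it;
\item for each segment of length in $[\ell_+/2,2\ell_+]$ and each $w\in\mathcal W$, there is a marked point within $\ell/3$ of it which has control $w$ and no marked neighbor.
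\end{enumerate}
\end{lem}

\begin{proof}
Mark the points independently with probability $r^a$, and choose their controls independently and uniformly. Fix $m>2d/\theta$. By the union bound, we can simultaneously avoid any $O(r^{-2d})$ events of probability $O(r^{m\theta})$.

For a segment as in item 1, there are $O(r^{-a+\theta})$ points with a site within $2r$ of it. The probability that at least $m$ of them are marked is $O(r^{m\theta})$. Similarly, a given point has at least $m$ marked neighbors with probability at most $r^{ma/2}$. We exclude all these events.

For a segment as in item 2, let $Y$ be the set of points of $Z$ within $\ell/3$ of it. The segment is $o(r)$-close to $M$, so $\#Y$ is comparable to $r^{-a-\theta}$. Call a pair of marked neighbors a \emph{conflict} if it meets $Y$. The probability of $m$ disjoint conflicts is at most $(\#Y\,r^{-a/2}r^{2a})^m=O(r^{m\theta})$, and we exclude this too. A maximal family of disjoint conflicts then covers fewer than $2m$ points and meets every conflict. So at most $2m(m+1)$ points belong to a conflict.

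The number of marked points of $Y$ with control $w$ is binomial, with mean comparable to $r^{-\theta}$. It exceeds $2m(m+1)$ except with probability smaller than any power of $r$. This gives item 2.
\end{proof}

A marked point $z$ is \emph{active} if it has no marked neighbor and $|f^i(z)-f^j(z)|>R$ for $-J\leq i<j\leq J$. Sites of active points are called active. They are more than $R$ apart. If $z$ is active, each $f^i(z)$ with $-J\leq i<0$ or $k\leq i\leq J$ is more than $R$ away from all active sites.

Fix a smooth $\psi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. If $z$ is active with control $(X_0,\dots,X_{k-1})$ and $y=f^j(z)$ is one of its sites, define on $B(y,r)$
\[
\phi(x)=\pi\big(x+\psi(|x-y|/r)X_j(x-y)\big).
\]
Let $V$ be the union of these disjoint open balls. Put $\phi=\Id$ outside $V$ and $g_1=f\circ\phi$. Then $\phi(y)=y$, and $D\phi=B_j+O(r)$ on $B(y,r/2)$. The $C^1$ distance from $\phi$ to the identity is at most a universal multiple of $\epsilon$ plus $O(r)$. Hence $g_1\in\cV$ for our choice of $\epsilon$.

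\subsection{Steering an arc to a prescribed control}

The next lemma says that an almost straight arc can reach any control at time $T$ without meeting the perturbation on the way.

\begin{lem}\label{steer}
Let $\gamma_J:[0,1]\to M$ be $C^1$. For $J\leq j\leq2T$, put $\gamma_j=f^{j-J}\circ\gamma_J$ and $v_j=\gamma_j'(0)$. Suppose that, throughout this range,
\begin{equation}\label{straight}
|v_J|\geq\lambda^J\ell,\qquad|v_{j+1}|\geq\lambda|v_j|,\qquad|\gamma_j'(t)-v_j|\leq\ell/100 .
\end{equation}
Then for each $w\in\mathcal W$ there are active points $z_0,z_1$ with control $w$, at distance at least $10\ell$, and parameters $t_0,t_1$ with $|\gamma_T(t_i)-z_i|\leq\ell$. Moreover, if $|t-t_i|\leq\ell/|v_T|$, then $t\in[0,1]$ and $\gamma_j(t)\notin V$ for $J\leq j<T$.
\end{lem}

\begin{proof}
Call $t$ \emph{bad} if one of the following holds:
\begin{itemize}
\item[(i)] $\gamma_j(t)\in V$ for some $J\leq j\leq T-J$;
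\item[(ii)] $|\gamma_{T+n}(t)-\gamma_T(t)|\leq3\Delta^{2J}r$ for some $1\leq n\leq2J$.
\end{itemize}
The arc $\gamma_j$ lies within $\ell$ of a union of at most $1+|v_j|/\ell_-$ segments of length at most $2\ell_-$. By Lemma~\ref{marking}, the parameters satisfying (i) for a given $j$ are covered by $km(1+|v_j|/\ell_-)$ intervals of length $3r/|v_j|$. For (ii), the derivative of $\gamma_{T+n}-\gamma_T$ is within $\ell/50$ of a vector of norm at least $(\lambda-1)|v_T|$. So each $n$ contributes one interval, of length $O(\Delta^{2J}r/|v_T|)$.

The total length of all these intervals is
\[
O\big(\lambda^{-J}+Tr^{a-\theta}+J\Delta^{2J}\lambda^{-T}\big)=o(1),
\]
and their number is $O(T+\lambda^{-J}|v_T|/\ell_-)$. Hence some interval without bad parameters has a $\gamma_T$-image of length at least a constant times $\min\{|v_T|/T,\lambda^J\ell_-\}$. Since $|v_T|\geq r^{-3a}\ell$ and $\lambda^J\ell_-\geq r^{-\theta}\ell_+$, this exceeds $5\ell_+$.

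Take five consecutive subarcs of length $\ell_+$ in this image. The second and the fourth are each within Hausdorff distance $\ell/3$ of a segment. Lemma~\ref{marking} gives marked points $z_0,z_1$, with control $w$ and no marked neighbor, within $\ell$ of points $\gamma_T(t_0),\gamma_T(t_1)$ of these two subarcs.

If $z_i$ were not active, we would have $|f^n(z_i)-z_i|\leq\Delta^{2J}r$ for some $1\leq n\leq2J$, and $t_i$ would satisfy (ii). So $z_i$ is active. Now let $|t-t_i|\leq\ell/|v_T|$. Then $t$ is not bad, which deals with $J\leq j\leq T-J$. For $T-J\leq j<T$, the point $\gamma_j(t)$ is within $3\Delta^J\ell\leq R/2$ of $f^{j-T}(z_i)$, hence outside $V$.
\end{proof}

\subsection{The branching process}

Put $N=H^3$. The \emph{weighted coordinates} of a vector $v$ in a frame $e$ are $(N^i\langle v,e_i\rangle)_{1\leq i\leq d}$. We give $\mathbb R^d$ the maximum norm, and let $C_i$ be the cone of vectors whose norm is attained among the first $i$ coordinates. A matrix $A$ is \emph{separated} if
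\[
|A_{ii}|\geq2|A_{i+1,i+1}|\quad(i<d),\qquad\sum_{j\neq i}|A_{ij}|\leq|A_{dd}|/4\quad(i\leq d).
\]
For such a matrix and $i<d$, looking at each coordinate gives
\begin{equation}\label{cones}
\begin{aligned}
u\in C_i&\ \Longrightarrow\ Au\in C_i\ \text{ and }\ \|Au\|\geq\tfrac34|A_{ii}|\,\|u\|,\\
Au\notin C_i&\ \Longrightarrow\ \|Au\|\leq\tfrac54|A_{i+1,i+1}|\,\|u\|.
\end{aligned}
\end{equation}
If $e$ is a frame at $z$ and $x$ is close to $z$, let $e[x]$ be the orthonormalization of $\Pi_xe$. It is within $O(|x-z|)$ of $e$.

Let $g$ be close to $g_1$, and let $Q\subset U$ be a non-empty invariant compact set of $g$, saturated by strong unstable leaves. A \emph{state} is a triple $(\gamma,z,e)$ such that:
\begin{itemize}
\item $z$ is active with control $w$, and $e$ is a frame at $z$ with $\gap(L(z,w),e)\geq3$;
\item $\gamma\subset B(z,2\ell)$ is an arc of length $\ell$ in a strong unstable leaf of $Q$;
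\item at each $x\in\gamma$, the weighted coordinates in $e[x]$ of the tangent vector lie in $C_1$.
\end{itemize}

\begin{lem}\label{branch}
Let $r$ be small, and let $g$ be so close to $g_1$ that $g^j$ and $g_1^j$ are $r^2$-close in the $C^1$ topology for $j\leq T$. For each state $(\gamma,z,e)$ there are two states $(\gamma^i,z_i,e^i)$, $i=0,1$, such that $\gamma^0,\gamma^1$ are subarcs of $g^T(\gamma)$ at distance at least $\ell$. For $x\in g^{-T}(\gamma^i)$, the matrix of $Dg^T(x)$ in the weighted coordinates of $e[x]$ and $e^i[g^T(x)]$ is separated.
\end{lem}

\begin{proof}
Parametrize $\gamma$ by $[0,1]$ with constant speed. The cone condition gives $|\gamma'(t)-\gamma'(0)|=O(\ell/N)$. For $j<k$, the arc $g_1^j(\gamma)$ lies in $B(f^j(z),r/2)$. For $k\leq j\leq J$ it lies in $B(f^j(z),R/2)$, hence outside $V$. Put $\gamma_j=f^{j-k}\circ g_1^k\circ\gamma$ for $k\leq j\leq2T$, so that $\gamma_J=g_1^J\circ\gamma$.

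We check \eqref{straight}. The points $\gamma_j(0)$ stay within $O(H^3r)$ of the $g$-orbit of $\gamma(0)$, hence in $U'$. Since $\gamma'(0)\in\mathcal C$, the first two conditions hold. The derivative of $f^{j-k}\circ g_1^k$ has norm at most $H^2$ and varies along $\gamma$ by $O(TH^4r)$. So $\gamma_j'$ varies by $O(\ell/H+TH^4r\ell)=o(\ell)$.

Let $y=f^T(z)$ and $\tilde e=L(z,w)_*e$. Lemma~\ref{controls} gives $w'\in\mathcal W$ with $\gap(L(y,w'),\tilde e)\geq4$. Apply Lemma~\ref{steer} with $w'$, and put $e^i=\tilde e[z_i]$. Since $|z_i-y|=O(Hr)$, we have $L(z_i,w')=L(y,w')+O(H^3r)$. These maps and their inverses have norm at most $H$. Hence the products $a_1\cdots a_j$ change by a relative error $O(H^{2d+3}r)=o(1)$, and $\gap(L(z_i,w'),e^i)\geq3$.

For $|t-t_i|\leq\ell/|v_T|$ we have $g_1^j(\gamma(t))=\gamma_j(t)$ up to time $T$. Let $\gamma^i$ be the subarc of $g^T(\gamma)$ of length $\ell$ centered at $g^T(\gamma(t_i))$. It lies in $B(z_i,2\ell)$, and its parameters lie in the above interval. For $x\in g^{-T}(\gamma^i)$, the matrix of $Dg^T(x)$ in the frames $e[x]$ and $e^i[g^T(x)]$ therefore differs by $O(H^3r)$ from the triangular matrix of $L(z,w)$ in $e$ and $\tilde e$.

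Passing to weighted coordinates multiplies the $(j,j')$ entry by $N^{j-j'}$. The entries above the diagonal become $O(H/N)$, and those below become $O(N^{d-1}H^3r)$. Both bounds are $O(H^{-2})$. The diagonal entries are at least $1/(2H)$, with consecutive ratios at least $3-o(1)$. So the matrix is separated. By \eqref{cones}, the arc $\gamma^i$ satisfies the cone condition.
\end{proof}

\begin{lem}\label{start}
If $r$ is small and $g$ is close enough to $g_1$, every such set $Q$ has a state.
\end{lem}

\begin{proof}
First take $g=g_1$. Fix $n$ with $\lambda^n\geq10(n+1)$ and put $\rho=R/(4\Delta^n)$, so that $r=o(\rho)$. Let $D\subset Q$ be a ball of radius $\rho$ in a strong unstable leaf. For $0\leq j<n$, the disc $g_1^j(D)$ has diameter at most $R/2$, so it meets at most one ball of $V$. Local leaves are graphs with uniformly bounded slope, so this intersection has diameter $O(r)$ in the leaf. The images in $g_1^n(D)$ of these intersections are at most $n$ sets of diameter less than $\rho$.

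On the other hand, $g_1^n(D)$ contains $n+1$ leaf balls of radius $\rho$ at mutual distances greater than $\rho$. One of them therefore has its first $n$ preimages outside $V$. Repeating this and taking a limit, we obtain a leaf ball $D\subset Q$ of radius $\rho$ with all its preimages outside $V$. These are also its preimages under $f$, and they are tangent to $\mathcal C$. Thus the curvature of $D$ is bounded independently of $r$.

Let $\gamma_J$ be a geodesic of $D$ of length $\rho$, with constant speed. We have $\rho\geq\lambda^J\ell$ because $\Delta\geq2\lambda$. As in Lemma~\ref{branch}, the orbit of $\gamma_J(0)$ stays in $U'$ for the time considered. The vectors $\gamma_j'$ vary by $O(H^6r^2)$. So \eqref{straight} holds, and the direction of $\gamma_T$ varies by $O(H^6r)=o(N^{-d})$.

Choose a frame $\tilde e$ at $\gamma_T(0)$ with first vector parallel to $v_T$, and a control for it by Lemma~\ref{controls}. Lemma~\ref{steer} gives an active point $z_0$ with this control, and a subarc of $\gamma_T$ of length $\ell$ in $B(z_0,2\ell)$. This subarc lies in $g_1^{T-J}(D)\subset Q$. As before, the gap for $(z_0,\tilde e[z_0])$ is at least $3$, and the tangent vectors lie in the interior of the cone. We have obtained a state whose defining conditions hold for all $C^1$-close arcs of length $\ell$.

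Now let $g^{(n)}\to g_1$, with corresponding sets $Q_n$. Any Hausdorff limit of the $Q_n$ is invariant under $g_1$ and saturated by its strong unstable leaves, so it has such a state. By continuity of the local leaves, $Q_n$ has a state for large $n$ along the subsequence. This proves the lemma.
\end{proof}

\subsection{The dominated splitting: end of the proof}

Fix a small $r$. Starting with Lemma~\ref{start} and iterating Lemma~\ref{branch}, we obtain states with arcs $\gamma^\omega$. The arcs $I_\omega=g^{-|\omega|T}(\gamma^\omega)$ satisfy item 2 of Proposition~\ref{tree}.

Let $K_0$ be the set of $x\in\Lambda_{g_1}(U)$ for which there are frames at all the points $g_1^{nT}(x)$, $n\in\mathbb Z$, making all the successive weighted matrices of $Dg_1^T$ separated. It is compact and $g_1^T$-invariant. Put $K=\bigcup_{0\leq j<T}g_1^j(K_0)$.

Let $P=A^{(n)}\cdots A^{(1)}$ be a product of these matrices. Apply \eqref{cones} to the span of the first $i$ coordinate vectors, and to the preimage under $P$ of the span of the last $d-i$. The minimax formula gives, with $C$ independent of $n$,
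\begin{equation}\label{singular}
\sigma_i(P)\geq C^{-1}\prod_{j=1}^n\tfrac34|A^{(j)}_{ii}|,\qquad\sigma_{i+1}(P)\leq C\prod_{j=1}^n\tfrac54|A^{(j)}_{i+1,i+1}|.
\end{equation}
So $\sigma_{i+1}/\sigma_i\leq C^2(5/6)^n$ for every $i<d$. Theorem~\ref{BG} gives the splitting into lines over $K$. The line $E_1$ is contained in $F$, so it is expanded. This is item 1.

For item 3, take $g\to g_1$ and unit vectors tangent to arcs $g^n(I_\omega)$, where both $n$ and $|\omega|T-n$ tend to infinity. Moving by fewer than $T$ iterates, we may suppose that $T$ divides $n$. By compactness of the space of frames, any limit vector $v$ is based at a point of $K_0$, and all the vectors $v_{-j}=Dg_1^{-jT}v$ have weighted coordinates in $C_1$. By domination, the norm of $Dg_1^{jT}$ on $E_2\oplus\dots\oplus E_d$ is comparable to its second singular value. Hence, by \eqref{cones} and \eqref{singular}, the component of $v=Dg_1^{jT}v_{-j}$ in that bundle is $O((5/6)^j)$ for every $j$. Therefore $v\in E_1$.

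Since $|g^n(I_\omega)|\leq\lambda^{n-|\omega|T}\ell$ and $E_1$ is continuous, item 3 follows. This completes the proof of Proposition~\ref{tree}.

\section{Avoiding walls at several scales: proof of Proposition~\ref{avoid}}\label{avoid section}

From now on $g_1,K,T,\ell$ are fixed. Constants denoted by $c,C$ depend only on these data and on Section~\ref{conventions}.

\subsection{Distortion along the arcs}

For $y\in K$, let $P_y$ be the projection of $\mathbb R^q$ onto $E_1(y)$ along $E_2(y)\oplus\dots\oplus E_d(y)\oplus(T_yM)^\perp$. Put
\[
\mathcal D_\tau(y)=\{v\neq0:\ |v-P_yv|\leq\tau|P_yv|\}.
\]
By domination, there is $p\geq1$ such that $D(g_1^p\circ\pi)(y)$ maps $\mathcal D_1(y)$ into $\mathcal D_{1/4}(g_1^p(y))$. Choose $\vartheta_0>0$ and a neighborhood $\cU\subset\cU(\vartheta_0)$ of $g_1$ so small that:
\begin{itemize}
\item if $g,h\in\cU$, and if $x$ and $g^p(x)$ are within $\vartheta_0$ of $y,y'\in K$ respectively, then $D(h^p\circ\pi)(x)$ maps $\mathcal D_1(y)$ into $\mathcal D_{1/2}(y')$;
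\item every vector within $\vartheta_0$ of a unit vector of $E_1(y)$ lies in $\mathcal D_{1/2}(y)$ and has norm at least $1/2$.
\end{itemize}
Let $\alpha>0$ be a small constant, specified in the next proof. Put $s_1=\alpha/\|g_1\|_2$, and fix $n_0\geq n(\vartheta_0)$ with $\lambda^{-n_0}\ell<s_1$. We shall take $\bar s<s_1$.

\begin{lem}\label{distortion}
There is $D>1$ such that, for each $\kappa\in(0,1)$, the following holds under \eqref{scales} if $\vep$ is small enough in terms of $\kappa$. If a subarc $A\subset I_\omega$ satisfies $|g^{|\omega|T}(A)|\geq D\kappa\ell$, then
\[
|g^n(A)|\geq\kappa|g^n(I_\omega)|
\]
whenever $n_0\leq n\leq|\omega|T$ and $|g^n(I_\omega)|\geq s_{d+1}$.
\end{lem}

\begin{proof}
We use downward induction on $n$. If $n>|\omega|T-n_0-p$, the ratio of the two lengths is at least $\Delta^{-n_0-p}D\kappa$, which suffices for large $D$.

Otherwise, consider the times $n+jp$, $0\leq j\leq j_*$, which do not exceed $|\omega|T-n_0$. Let $l_j=|g^{n+jp}(I_\omega)|$, and define $i=i(j)$ by $s_{i+1}\leq l_j<s_i$. Let $u_j$ and $v_j$ be the chords of $g^{n+jp}(I_\omega)$ and $g^{n+jp}(A)$, that is, the differences of their endpoints. By Proposition~\ref{tree}, these arcs are $\vartheta_0$-close to some $y_j\in K$. The chords lie in $\mathcal D_{1/2}(y_j)$, and each has at least half the length of its arc.

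Fix $x\in A$ and put $L_j=D(g_{i(j)}^p\circ\pi)(g^{n+jp}(x))$. Taylor's formula and \eqref{scales} give
\[
|v_{j+1}-L_jv_j|\leq C\big(\alpha l_j|v_j|/s_i+\vep s_{i+1}\big).
\]
We have $|v_j|\leq2|v_{j+1}|$, and $|v_{j+1}|\geq\kappa l_j/2$ by induction. Therefore
\[
|v_{j+1}-L_jv_j|\leq C\delta_j|v_{j+1}|,\qquad\text{where}\quad\delta_j=\alpha\frac{l_j}{s_i}+\frac{\vep}{\kappa}\,\frac{s_{i+1}}{l_j}.
\]
The same estimate holds for $u_j$. The numbers $l_j$ grow at least geometrically and $i(j)$ takes at most $d$ values, so $\sum_j\delta_j\leq C(\alpha+\vep/\kappa)$.

Let $\xi_{j_*}$ be a linear form with the same kernel as $P_{y_{j_*}}$, and put $\xi_j=\xi_{j+1}\circ L_j$. Then $\xi_j$ does not vanish on $\mathcal D_1(y_j)$. This cone contains the ball of radius $c|v|$ about each $v\in\mathcal D_{1/2}(y_j)$, so
\[
|\xi_j(v)|\geq c\|\xi_j\|\,|v|\quad\text{on }\mathcal D_{1/2}(y_j).
\]
It follows that $|\xi_j(v_j)/\xi_{j+1}(v_{j+1})-1|\leq C\delta_j$, and likewise for $u_j$. The constants so far do not depend on $\alpha$, $n_0$, $D$ or $\kappa$. We choose $\alpha$ and $\vep/\kappa$ so small that the product of these errors gives
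\[
\Big|\frac{\xi_0(v_0)}{\xi_0(u_0)}\Big|\geq\frac12\Big|\frac{\xi_{j_*}(v_{j_*})}{\xi_{j_*}(u_{j_*})}\Big| .
\]
Hence $|g^n(A)|/|g^n(I_\omega)|\geq c\Delta^{-n_0-p}D\kappa$. Taking $D\geq c^{-1}\Delta^{n_0+p}$ closes the induction.
\end{proof}

\subsection{Choice of a branch: end of the proof}

Choose an integer $\nu$ so large that $\kappa=\Delta^{-\nu T}/D$ satisfies
\begin{equation}\label{count}
2bd\Big(1+\frac{\log(1/\kappa)}{\log\lambda}\Big)<2^\nu .
\end{equation}
This is possible because the left side is affine in $\nu$. Take $\vep$ from Lemma~\ref{distortion} and put $\beta=\kappa^4/100$. Choose $\vartheta\leq\beta$ such that $W$ contains the closed $\vartheta$-neighborhood of $K$ in $M$. Shrink $\cU$ into $\cU(\vartheta)$, put $n_*=\max\{n_0,n(\vartheta)\}$, and take $\bar s<\min\{s_1,\Delta^{-\nu T-n_*}\ell\}$.

Let $g$ and $Q$ be as in Proposition~\ref{avoid}. The \emph{descendants} of $I_\omega$ are the $2^\nu$ arcs $I_{\omega\omega'}$ with $|\omega'|=\nu$. Each descendant, and each subarc between two descendants, has length at least $\Delta^{-\nu T}\ell=D\kappa\ell$ at time $|\omega|T$. So Lemma~\ref{distortion} applies to all of them.

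A pair $(i,n)$ with $2\leq i\leq d$ and $n\geq n_*$ is \emph{critical} for $\omega$ if
\[
\kappa s_i\leq|g^n(I_\omega)|\leq s_i .
\]
There are at most $d(1+\log(1/\kappa)/\log\lambda)$ critical pairs. For each of them, $n\leq|\omega|T-n_*$ by the choice of $\bar s$. By Lemma~\ref{distortion}, the $g^n$-images of distinct descendants are separated by at least $\kappa^2s_i$ along the arc.

By item 3 of Proposition~\ref{tree}, the arc $g^n(I_\omega)$, parametrized by length, stays within $\beta s_i$ of a unit speed straight line. The parameters at which a line is within $3\beta s_i$ of a given sphere of radius $s_i$ are covered by two intervals of length $\sqrt{12\beta}\,s_i<\kappa^2s_i$. Hence each shell of $\Omega(s_i)$ meets the images of at most two descendants, and $\Omega(s_i)$ meets those of at most $2b$. By \eqref{count}, some descendant $I$ satisfies $g^n(I)\cap\Omega(s_i)=\emptyset$ for all critical pairs $(i,n)$.

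Starting from the empty word and always choosing such a descendant, we get nested arcs $I^0\supset I^1\supset\cdots$ with a common point $x\in Q$. Fix $n\geq n_*$ and $2\leq i\leq d$. The lengths $|g^n(I^j)|$ start above $s_i$ and tend to $0$. Let $j\geq1$ be the first index with $|g^n(I^j)|\leq s_i$. Then $n\leq(j-1)\nu T$, since otherwise this length would be at least $\Delta^{-\nu T}\ell>s_i$. Lemma~\ref{distortion}, applied to $I^j\subset I^{j-1}$, gives $|g^n(I^j)|\geq\kappa s_i$. So $(i,n)$ is critical for $I^j$, and $g^n(x)\notin\Omega(s_i)$. Also $g^n(x)\in W$, by item 3 of Proposition~\ref{tree}.

The walls are open, so the $\omega$-limit set of $x$ is a non-empty invariant subset of $Q$ contained in $W\setminus\bigcup_i\Omega(s_i)$. This completes the proof of Proposition~\ref{avoid}.

\begin{thebibliography}{99}

\bibitem{abc} F. Abdenur, C. Bonatti and S. Crovisier, Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms, \emph{Israel J. Math.} 183 (2011), 1--60.

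\bibitem{bg} J. Bochi and N. Gourmelon, Some characterizations of domination, \emph{Math. Z.} 263 (2009), 221--231.

\bibitem{bc} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004), 33--104.

\bibitem{bd96} C. Bonatti and L. J. D\'iaz, Persistent nonhyperbolic transitive diffeomorphisms, \emph{Ann. of Math.} 143 (1996), 357--396.

\bibitem{bd} C. Bonatti and L. J. D\'iaz, On maximal transitive sets of generic diffeomorphisms, \emph{Publ. Math. IH\'ES} 96 (2002), 171--197.

\bibitem{bdv} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem{c3} S. Crovisier, Partial hyperbolicity far from homoclinic bifurcations, \emph{Adv. Math.} 226 (2011), 673--726.

\bibitem{c4} S. Crovisier, Dynamics of $C^1$-diffeomorphisms: global description and prospects for classification, \emph{Proceedings of the ICM}, Seoul, 2014; arXiv:1405.0305.

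\bibitem{cpo} S. Crovisier and R. Potrie, Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms, arXiv:2607.04496.

\bibitem{cps} S. Crovisier, R. Potrie and M. Sambarino, Finiteness of partially hyperbolic attractors with one-dimensional center, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020); arXiv:1706.08684.

\bibitem{cpu} S. Crovisier and E. Pujals, Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms, \emph{Invent. Math.} 201 (2015), 385--517.

\bibitem{csy} S. Crovisier, M. Sambarino and D. Yang, Partial hyperbolicity and homoclinic tangencies, \emph{J. Eur. Math. Soc.} 17 (2015), 1--49.

\bibitem{f} J. Franks, Necessary conditions for stability of diffeomorphisms, \emph{Trans. Amer. Math. Soc.} 158 (1971), 301--308.

\bibitem{hps} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

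\bibitem{m} V. M. Millionshchikov, Systems with integral separateness which are everywhere dense in the set of all linear systems of differential equations, \emph{Differ. Uravn.} 5 (1969), 1167--1170.

\bibitem{s} W. M. Schmidt, On badly approximable numbers and certain games, \emph{Trans. Amer. Math. Soc.} 123 (1966), 178--199.

\bibitem{w} X. Wang, On the dominated splitting of Lyapunov stable aperiodic classes, \emph{Nonlinearity} 28 (2015); arXiv:1506.07784.

\bibitem{y} J. Yang, Lyapunov stable chain recurrent classes, preprint, 2007.

\end{thebibliography}

\end{document}
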